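\documentclass[12pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Af}{\mathbb{A}_f}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\SO}{{\rm SO}}
\newcommand{\Or}{{\rm O}^+}
\newcommand{\Ost}{\widetilde{{\rm O}}^+}
\DeclareMathOperator{\divi}{div}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Heegner divisors of bounded norm]{Finiteness of lattices with modular forms supported on Heegner divisors of bounded norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

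\begin{abstract}
We call an even lattice of signature $(2,n)$ $m$-bounded if it carries a meromorphic modular form whose divisor is nonzero and is defined by vectors of norm $\geq -2m$. For every $m$ we prove that such lattices are finite in number, in the whole range $n\geq1$. For $n\ne2$ their discriminant is essentially at most $(35m/(n+2))^{n+2}$, where the exponent is optimal. For holomorphic forms the largest possible $n$ is $24m+2$. The holomorphic case $m=1$ is that of $2$-reflective lattices, treated by Ma for $n\geq7$ and by Wang for $n\geq5$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Reflective modular forms entered the theory of orthogonal groups through the infinite products of Borcherds \cite{Bo1}, \cite{Bo2} and the automorphic corrections of Gritsenko and Nikulin \cite{G-N1}. They occur as denominators of Lorentzian Kac--Moody algebras and as equations of discriminants in moduli spaces of $K3$ surfaces. Gritsenko and Nikulin \cite{G-N1}, \cite{G-N2} predicted that only finitely many lattices carry them, and Ma \cite{Ma1} confirmed this for $2$-reflective forms in dimension at least $7$. In this article we show that the finiteness depends neither on reflections, nor on holomorphy, nor on the dimension. It is enough that the divisor is defined by short vectors.

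Let $L$ be an even lattice of signature $(2,n)$ with $n\geq1$, and let $A_L=L^{\vee}/L$. We fix a connected component $\D_L$ of
\[
\{\, \C z\in\mathbb{P}(L\otimes\C) \mid (z,z)=0,\ (z,\bar z)>0 \,\}.
\]
Let $\Or(L)$ be the group of isometries of $L$ preserving $\D_L$, and $\Ost(L)$ the kernel of its action on $A_L$. A vector $l$ of negative norm defines the divisor $\Hc_l=l^{\perp}\cap\D_L$. For an integer $m\geq1$ we put
\[
\Hc_{\leq m}=\bigcup_{l\in L,\ -2m\leq(l,l)<0}\Hc_l .
\]
A meromorphic modular form is called \textit{$m$-bounded} if its divisor on $\D_L$ is nonzero and supported on $\Hc_{\leq m}$. The weight and the multiplicities are arbitrary. We call $L$ $m$-bounded if it has such a form for $\Ost(L)$. For $n\geq3$, the lattices with a holomorphic $1$-bounded form are exactly the $2$-reflective lattices of \cite{Ma1}. For $n\leq 2$, asking for a nonzero divisor excludes the trivial examples $\Delta(\tau)$ and $\Delta(\tau_1)\Delta(\tau_2)$.

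\begin{theorem}\label{main}
Let $m\geq1$.
\begin{enumerate}
\item The $m$-bounded lattices of signature $(2,n)$, for all $n\geq1$ together, form finitely many isometry classes.
\item For each $\varepsilon>0$ there is a constant $C_{\varepsilon}$, independent of $m$ and $n$, such that every $m$-bounded lattice with $n\ne2$ satisfies
\[
|A_L|^{1-\varepsilon}\leq C_{\varepsilon}\Bigl(\frac{35\,m}{n+2}\Bigr)^{n+2}.
\]
For $n=2$ we have $|A_L|\leq C_{\varepsilon}m^{8+\varepsilon}$.
\item If $L$ has a holomorphic $m$-bounded form, then $n\leq24m+2$. The value $n=24m+2$ is attained by the even unimodular lattice $II_{2,24m+2}$ and by no other lattice.
\end{enumerate}
\end{theorem}

For $n\geq3$, part (1) says that the components of $\Hc_{\leq m}$ and the Hodge class are linearly independent in ${\rm Pic}(\Ost(L)\backslash\D_L)\otimes\Q$ for all but finitely many $L$. In (2) the exponent $n+2$ cannot be lowered, and $35$ cannot be replaced by a number below $24$ (Remark \ref{rem:sharp}).

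There is also a version invariant under scaling. The \textit{index} of a primitive vector $l\in L$ of negative norm is $[L:\Z l\oplus(l^{\perp}\cap L)]$. The reflective vectors are those of index $1$ or $2$. We call $L$ \textit{primitive} if it is not of the form $L'(a)$ with $L'$ even and $a>1$.

\begin{theorem}\label{thm:index}
For each $m$, only finitely many primitive even lattices $L$ of signature $(2,n)$, $n\geq1$, have a meromorphic modular form for $\Ost(L)$ whose divisor is nonzero and is defined by vectors of index $\leq2m$.
\end{theorem}

For holomorphic forms and $m=1$, Ma \cite{Ma1} proved Theorem \ref{main} (3), and (1) in the range $n\geq7$. Wang \cite{Wa1} extended the range to $n\geq5$ and listed the $2$-reflective lattices with $n\geq8$. For general holomorphic reflective forms, finiteness was proved by Wang \cite{Wa2} for lattices containing two hyperbolic planes $2U$, by Ma \cite{Ma2} for bounded slope and $n\geq4$, and by Li and Wang \cite{L-W} for bounded multiplicities and $n\geq3$. The last paper also bounds the modular groups.

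The proofs in \cite{Ma1}, \cite{Ma2}, \cite{L-W} compare the weight of the form with the volume of its divisor, so they need a bound on the multiplicities relative to the weight. For meromorphic forms no such bound is available, since the weight can be zero. Our substitute is a lower bound for the volume of the \textit{support} of the divisor. Let $\omega$ be the Chern form of the line bundle of modular forms of weight $1$. For a union $\Hc$ of finitely many orbits of divisors $\Hc_l$ under a torsion-free arithmetic group $\Gamma$, put
\[
\deg\Hc=\int_{\Gamma\backslash\Hc}\omega^{n-1}\Big/\int_{\Gamma\backslash\D_L}\omega^{n}.
\]
This does not depend on $\Gamma$.

\begin{theorem}\label{thm:degree}
Let $n\geq2$ and let $p$ be an odd prime not dividing $|A_L|$. Let $F$ be a meromorphic modular form for a congruence subgroup of $\Or(L)$ of level prime to $p$. Suppose that the support $\Hc$ of $\divi(F)$ is a nonempty union of divisors $\Hc_l$, with $l\in L$ primitive. If $n=2$, suppose also that $p\nmid(l,l)$ for these $l$. Then
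\[
\deg\Hc\geq\frac{1}{7p^2}.
\]
\end{theorem}

The constants $C_\varepsilon$ are effective, but we do not obtain a list of the lattices. We also leave open the best constant in Theorem \ref{main} (2), and whether $8$ can be replaced by $4$ when $n=2$.

Theorem \ref{main} (3) is proved in \S\ref{sec:high}, by a direct extension of \cite[\S3]{Ma1}. The main work is in \S\ref{sec:sparse}, where we prove Theorem \ref{thm:degree} and its counterpart for $n=1$. As in \cite{Ma1} we restrict the form to a curve. Instead of a curve from a finite list we take a nearly equidistributed one, and we study the restricted divisor in the Jacobian by a $p$-adic argument. In \S\ref{sec:finite} Siegel's formula gives an upper bound for the degree, and the two bounds together give the finiteness. Preliminaries are collected in \S\ref{sec:reduction}.

\section{Basic reductions}\label{sec:reduction}

A meromorphic modular form means a nonzero quotient of two holomorphic modular forms, where holomorphy at the cusps is required when it is not automatic. We write $V=L\otimes\Q$, and $L_v$, $V_v$ for the completions at a prime $v$. The identity component of $\SO(V\otimes\R)$ is denoted by $G$. For primitive $l\in L$ we define $\divi(l)>0$ by $(l,L)=\divi(l)\Z$. The index of $l$ is then $|(l,l)|/\divi(l)$. Constants implied by $\ll$ are absolute, and those implied by $\ll_\varepsilon$ depend only on $\varepsilon$.

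For holomorphic forms the choice of the modular group is immaterial.

\begin{lemma}[{cf.~\cite[\S2]{Ma1}}]\label{lem:norm}
Suppose that $L$ has a holomorphic $m$-bounded form for some finite-index subgroup of $\Or(L)$ and some character of finite order. Then every even overlattice $L'\supseteq L$ has a holomorphic $m$-bounded form for $\Ost(L')$.
\end{lemma}

\begin{proof}
A power of the form is modular, with trivial character, for a finite-index subgroup of $\Ost(L')$. Multiply its translates by coset representatives. The divisors of the factors are effective and nonzero, and they lie on the divisor $\Hc_{\leq m}$ of $L'$.
\end{proof}

For meromorphic forms the divisors in such a product may cancel. This is why we fix the group $\Ost(L)$ in the definition.

Next we recall the fields of definition. Let $p$ be an odd prime not dividing $|A_L|$, and $M$ a multiple of $4$ prime to $p$. Let $K\subset\SO(V)(\Af)$ be the principal congruence subgroup of level $M$ with respect to $L$. The group $\Gamma_M=\SO(V)(\Q)\cap G\cap K$ is torsion-free, and it lies in $\Ost(L)$ if $|A_L|$ divides $M$. For a subspace $V'\subset V$ of signature $(2,n')$ with $n'\geq1$, put
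\[
K'=K\cap\SO(V')(\Af),\qquad X_{V'}=(\Gamma_M\cap\SO(V'))\backslash\D_{V'},
\]
where $\D_{V'}=\D_L\cap\mathbb{P}(V'\otimes\C)$. Then $X_{V'}$ is a connected component of the Shimura variety of $\SO(V')$ of level $K'$. These Shimura varieties, and their natural maps to that of $\SO(V)$, are defined over $\Q$ (\cite{De}; see also \cite[\S1]{Ku}). The Galois group permutes the components transitively. It acts by class field theory through
\[
\Af^{\times}/\Q_{>0}\,(\Af^{\times})^2\,\theta(K'),
\]
where $\theta$ is the spinor norm. We fix an embedding $\overline{\Q}\subset\overline{\Q}_p$, write $\Q_{p^2}$ for the unramified quadratic extension of $\Q_p$, and put $\Gc={\rm Gal}(\overline{\Q}_p/\Q_{p^2})$.

\begin{lemma}\label{lem:field}
If $L_p\cap V'_p$ contains a unimodular sublattice of rank $2$, then $X_{V'}$ and the map $X_{V'}\to X_V$ are defined over $\Q_{p^2}$. In particular, for $n\geq2$ the image of each $\Hc_l$ in $X_V$ is defined over $\Q_{p^2}$.
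\end{lemma}

\begin{proof}
The sublattice splits off $L_p$, so $\theta(K')\supset\Z_p^{\times}$. Hence $X_{V'}$ and $X_V$ are defined over a multiquadratic field unramified at $p$, and such a field lies in $\Q_{p^2}$. A primitive vector $l$ lies in a unimodular sublattice of $L_p$ of rank $\leq2$. Its complement is unimodular of rank $\geq n$, so we may take $V'=l^{\perp}$ when $n\geq2$.
\end{proof}

Finally, the degree of $\Hc$ is the density of its intersection points with a random curve. We give $\Gamma\backslash G$ the invariant probability measure.

\begin{lemma}\label{lem:mean}
Let $n\geq2$, let $\Gamma\subset G$ be a torsion-free arithmetic group, and let $\Hc$ be a union of finitely many $\Gamma$-orbits of divisors $\Hc_l$. For a compact set $B\subset\D_L$, let $N_B(g)$ be the number of components of $\Hc$ meeting $gB$. Then $N_B$ is upper semicontinuous and integrable on $\Gamma\backslash G$. If $W\subset V$ has signature $(2,1)$ and $B\subset\D_W$ is a closed disc with $\int_B\omega=1$, then $\int N_B=\deg\Hc$.
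\end{lemma}

\begin{proof}
Semicontinuity follows from the local finiteness of $\Hc$. Let $\Gamma_l$ be the stabilizer of $\Hc_l$. After unfolding, the orbit of $\Hc_l$ contributes the measure of $\{g\in\Gamma_l\backslash G\mid gB\cap\Hc_l\ne\emptyset\}$. This is finite because $\Gamma_l\backslash\Hc_l$ has finite volume.

Thus $\int_{\Gamma\backslash G}g^*[\Hc]\,dg$ is a well-defined $G$-invariant current of type $(1,1)$, and so a multiple of $\omega$. (For $n=2$ one uses that the contribution of the orbit of $\Hc_l$ is also invariant under the reflection in $l$, which exchanges the two factors of $\D_L$.) Pairing with $\phi\,\omega^{n-1}$ for a test function $\phi$ and unfolding shows that the multiple is $\deg\Hc$. Now integrate over $B$. For almost all $g$, each component meeting $g\D_W$ does so transversally in one point. Fubini's theorem gives the formula.
\end{proof}

\section{Holomorphic forms in high dimension}\label{sec:high}

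In this section we prove Theorem \ref{main} (3). For $m=1$ the argument is that of \cite[Proposition 3.1]{Ma1}, where it is credited to the referee.

\begin{proposition}\label{prop:high}
Let $n\geq24m+2$. Then $L$ has a holomorphic $m$-bounded form if and only if $L\simeq II_{2,24m+2}$.
\end{proposition}

\begin{proof}
The form $\Delta^{-m}=q^{-m}+\cdots$ has weight $-12m$ and positive coefficients. Its Borcherds lift \cite{Bo1} is a holomorphic $m$-bounded form for $II_{2,24m+2}$.

Conversely, let $F$ be such a form for $L$, and suppose first that $L$ contains $2U$. By the Eichler criterion, the $\Ost(L)$-orbit of a primitive vector $l$ is determined by the norm of $l/\divi(l)$ and its class in $A_L$. Hence $\divi(F)$ is a linear combination of the Heegner divisors of discriminant $(\mu,-t)$, with $\mu\in A_L$ and $0<t\leq m$. The value $t=m$ requires $\divi(l)=1$, so it occurs only with $\mu=0$.

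By Bruinier's converse theorem \cite[Theorem 5.12]{Br}, a power of $F$ is, up to a constant, the Borcherds lift of a weakly holomorphic form $f\ne0$ of weight $1-n/2$ for the Weil representation on $\C[A_L]$, whose principal part is given by this combination. Then $\Delta^mf$ is holomorphic of weight $12m+1-n/2\leq0$, and its constant term is a multiple of the basis vector $\mathbf{e}_0$. Therefore the weight is $0$ and $\Delta^m f$ is a nonzero constant multiple of $\mathbf{e}_0$. But $\mathbf{e}_0$ is invariant under the Weil representation only when $A_L=0$. So $L\simeq II_{2,24m+2}$.

In general, let $L'$ be a maximal even overlattice of $L$. The group $A_{L'}$ has length $\leq3$, so $L'$ contains $2U$ by \cite{Ni}. Lemma \ref{lem:norm} and the first case give $L'\simeq II_{2,24m+2}$. If $L\ne L'$, choose $L\subset L''\subset L'$ with $[L':L'']$ prime. Then $A_{L''}$ is nonzero of length $\leq2$, and the same reasoning for $L''$ gives a contradiction.
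\end{proof}

\begin{remark}\label{rem:sharp}
The lattice $L=II_{2,24k+2}(a)$ is $m$-bounded for $m=ka$, and it satisfies $|A_L|=(24m/(n-2))^{n+2}$. Letting $a\to\infty$ shows that the exponent in Theorem \ref{main} (2) is optimal; rescaling any one example shows the same for each $n$. Letting $k\to\infty$ with $a=1$ shows that the constant must be at least $24$.
\end{remark}

\section{Absence of sparse divisors}\label{sec:sparse}

In \S\ref{ssec:curve} we show that a few CM points on a large Shimura curve cannot form the divisor of a modular form. In \S\ref{ssec:choice} we find a curve to which this applies and deduce Theorem \ref{thm:degree}.

\subsection{CM points on a curve}\label{ssec:curve}

The argument combines $p$-adic abelian integrals \cite{Co} with Ogg's method \cite{Og} of bounding gonality by counting supersingular points. Buium and Poonen \cite{B-P} earlier studied relations among the images of CM points in a fixed elliptic curve by $p$-adic means, using the congruence relation and Serre--Tate theory.

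Let $W$ be a rational quadratic space of signature $(2,1)$, so that $\SO(W)$ is the projective unit group of an indefinite quaternion algebra, possibly split. Let $p$ be an odd prime. Let $K'=\prod K'_v\subset\SO(W)(\Af)$ be a compact open subgroup such that $K'_p$ is the stabilizer of a unimodular lattice and $K'_2$ acts trivially on some lattice modulo $4$. Let $Y$ be the Shimura curve of level $K'$, with its cusps added. Its components are defined over $\Q_{p^2}$. On each of them modular forms of weight $1$ are the sections of the log canonical bundle, whose degree
\[
\chi=2g-2+\#\{\text{cusps}\}
\]
is the $\omega$-area of the component and is the same for all components.

The \textit{depth} of a CM point is the exponent of $p$ in the conductor of its CM order. It is invariant under the Galois group. The point is \textit{ordinary} if $p$ splits in its CM field. Let $\Oc$ be the ring of Witt vectors of $\overline{\F}_p$. We use four standard facts. No diamond operator appears in them, because the group is adjoint.

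\begin{enumerate}
\item[(C1)] $Y$ has a smooth proper model over $\Z_p$, in which distinct cusps have distinct reductions. The Hecke correspondence $T_p$ is symmetric, of degree $p+1$, and \'etale away from the cusps. The reduction of $T_py$ is ${\rm Fr}(\bar y)+p\,{\rm Fr}^{-1}(\bar y)$. See \cite{D-R}, \cite{Ca}, \cite{Bu}.
\item[(C2)] The reduction of each component has $(p-1)\chi/2$ supersingular points, all rational over $\F_{p^2}$. See \cite{D-R}, \cite{Ih}.
\item[(C3)] If $y$ is a CM point of depth $k\geq1$, then $T_py$ consists of one point of depth $k-1$ and $p$ points of depth $k+1$. If $k=0$, it contains a point of depth $1$. See \cite[\S6]{C-V}.
\item[(C4)] The residue disc of an ordinary point has a Serre--Tate parameter $\xi$, defined over $\Oc$. The CM points of depth $k$ in the disc are those at which $1+\xi$ is a primitive $p^k$-th root of unity. See \cite{Ka}.
\end{enumerate}

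For each point $x\in Y(\overline{\F}_p)$ we fix a formal parameter $\xi_x$ over $\Oc$, using that of (C4) if $x$ is ordinary. A regular differential $\eta$ over $\Oc$ has expansions
\[
\eta=\sum_{j\geq1}a_{x,j}\,\xi_x^{j-1}d\xi_x,\qquad a_{x,j}\in\Oc .
\]

\begin{lemma}\label{lem:jets}
Let $Z=\sum J_x\,x$ be an effective $\F_{p^2}$-rational divisor of degree $<\chi/(4p)$ on the reduction of a component of $Y$. Then the coefficients $a_{x,j}$ with $j\leq J_x$ can be prescribed arbitrarily in $\Oc$.
\end{lemma}

\begin{proof}
If $h^0(Z)\geq2$, the reduced curve has a map to $\mathbb{P}^1$ of degree $\leq\deg Z$ defined over $\F_{p^2}$. Then (C2) gives
\[
(p-1)\chi/2\leq(p^2+1)\deg Z<(p^2+1)\chi/(4p),
\]
which is false for $p\geq3$. So $h^0(Z)=1$. By Serre duality, $H^0(\Omega^1)\to\Omega^1|_Z$ is surjective on the special fibre. Nakayama's lemma gives the assertion over $\Oc$.
\end{proof}

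\begin{proposition}\label{prop:curve}
Let $C$ be a component of $Y$ and $S\subset C$ a finite $\Gc$-stable set of CM points. Let $D\ne0$ be an integral divisor supported on $S$. Suppose that a positive multiple of $D$ is, away from the cusps, the divisor of a meromorphic modular form on $C$.
\begin{enumerate}
\item[(a)] We have $|S|/\chi\gg 1/(p^2\log(p\chi))$.
\item[(b)] If $D$ is $\Gc$-invariant and its coefficient at some ordinary point is prime to $p$, then $|S|/\chi\geq1/(7p^2)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textit{Step 1: a torsion divisor.} Let $\sigma\in{\rm Gal}(\overline{\Q}_p/\Q_p)$ lift the Frobenius, and put
\[
\Phi=T_p-\sigma-p\,\sigma^{-1},\qquad E=\Phi(D).
\]
By (C1), every divisor in the image of $\Phi$ reduces to zero. Thus $E$ has degree zero on each residue disc, and $\Phi$ kills cuspidal divisors. In ${\rm Pic}(Y_{\overline{\Q}_p})\otimes\Q$, the operator $\Phi$ preserves the span of the log canonical classes of the components. Up to a cuspidal $\Q$-divisor, $D$ lies in this span. Hence so does $E$. As $E$ has degree zero on each component, its class is torsion.

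The divisor $E$ is supported on $\Sigma=T_pS\cup\sigma S$, since $\sigma^{-1}S=\sigma S$. The set $\Sigma$ is $\Gc$-stable, lies on the component $\sigma C$, and satisfies $|\Sigma|\leq(p+2)|S|$. Let $\Sigma_x$ be its part in the residue disc of $x$. Put
\[
s_x=|\Sigma_x|,\qquad N_{x,j}=\sum_{y\in\Sigma_x}E(y)\,\xi_x(y)^j ,
\]
where $E(y)$ is the coefficient of $y$. Note that $N_{x,0}=0$. Any divisor $\sum J_x\,x$ in which $J_x$ depends only on $s_x$ is $\F_{p^2}$-rational.

Integration of $\eta$ is a homomorphism from the Jacobian to a $\Q$-vector space, and within a residue disc it is computed by a formal primitive \cite{Co}. It vanishes on the torsion class of $E$, so
\begin{equation}\label{eq:abel}
\sum_x\sum_{j\geq1}a_{x,j}\,\frac{N_{x,j}}{j}=0\qquad\text{for every }\eta .
\end{equation}

\textit{Step 2: $E$ is nonzero.} Take $y$ in the support of $D$ of maximal depth $k$, and $y'\in T_py$ of depth $k+1$. By (C3), $y$ occurs once in $T_py'$ and the other points of $T_py'$ have depth $k+2$. Since $T_p$ is symmetric and $\sigma$ preserves depth, $E(y')=D(y)\ne0$.

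In case (b), take instead $y$ of maximal depth among the ordinary points with $p\nmid D(y)$. The same argument modulo $p$ gives an ordinary point $y'$ of depth $\geq1$ with $p\nmid E(y')$.

\textit{Step 3: proof of (a).} Normalize $\ord(p)=1$. Let $\nu$ be the minimum of $\ord N_{x,j}$ over all $x$ and $1\leq j<s_x$, attained at $(x_0,j_0)$. It is finite by Step 2 and the Vandermonde determinant. Since $\Sigma_x$ is stable under inertia, the numbers $\xi_x(y)$, $y\in\Sigma_x$, are the roots of a monic polynomial $P_x\in\Oc[\xi]$ congruent to $\xi^{s_x}$ modulo $p$. Thus $\xi^j$ is divisible by $p^{\lfloor j/s_x\rfloor}$ in $\Oc[\xi]/(P_x)$, and
\[
\ord N_{x,j}\geq\nu+\lfloor j/s_x\rfloor .
\]
For $s_x>0$ put $J_x=s_x\lceil2\log_2s_x+6\rceil$. If $j>J_x$ and $r=\lfloor j/s_x\rfloor$, then
\[
\ord j<\log_2(r+1)+\log_2s_x\leq\log_2(r+1)+r/2-3<r .
\]
Hence $\ord(N_{x,j}/j)>\nu$ for all $j>J_x$.

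Suppose that $\sum J_x<\chi/(4p)$. By Lemma \ref{lem:jets} we can choose $\eta$ with $a_{x_0,j_0}=j_0$ and with all other $a_{x,j}$, $j\leq J_x$, equal to zero. The left side of \eqref{eq:abel} then has valuation $\nu$, a contradiction. Therefore
\[
|\Sigma|\,(2\log_2|\Sigma|+7)\geq\chi/(4p).
\]
We may assume $|S|\leq\chi$, and then this gives (a).

\textit{Step 4: proof of (b).} Now $E$ is $\Gc$-invariant. Decompose $\Sigma_x$ into inertia orbits, with sizes $e_i$, minimal polynomials $P_i\in\Oc[\xi]$, and coefficients $c_i\in\Z$ in $E$. Write
\[
T^{e_i}P_i(1/T)=1+p\,R_i(T),\qquad R_i\in T\Oc[T],\quad \deg R_i\leq e_i .
\]
Since $p$ is odd,
\[
\sum_{j\geq1}\frac{N_{x,j}}{j}\,T^j=-\sum_ic_i\log(1+pR_i)\equiv-p\sum_ic_iR_i \pmod{p^2\Oc[[T]]}.
\]
In particular $N_{x,j}/j\in p^2\Oc$ for $j>s_x$.

Let $x_0$ be the reduction of the ordinary point $y'$ from Step 2. By (C4), each $P_i$ for $x_0$ is either $\xi$, in which case $R_i=0$, or the $p^k$-th cyclotomic polynomial in $1+\xi$ for some $k\geq1$. The latter are Eisenstein polynomials of pairwise different degrees, so their $R_i$ are linearly independent modulo $p$. One of them has $p\nmid c_i$. Hence $\ord(N_{x_0,j_0}/j_0)=1$ for some $j_0\leq s_{x_0}$.

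Suppose that $|\Sigma|<\chi/(4p)$. By Lemma \ref{lem:jets} we can choose $\eta$ with $a_{x_0,j_0}=1$ and with all other $a_{x,j}$, $j\leq s_x$, equal to zero. The left side of \eqref{eq:abel} then has valuation $1$, a contradiction. So $|S|\geq\chi/(4p(p+2))\geq\chi/(7p^2)$.
\end{proof}

\subsection{Choice of the curve}\label{ssec:choice}

Let $L$, $p$, $F$, $\Hc$ be as in Theorem \ref{thm:degree}. Choose $M$ as in \S\ref{sec:reduction} such that $F$ is modular for $\Gamma_M$. We say that $V$ is \textit{split} if $V\simeq2U\otimes\Q$. The next lemma is a weak form of the equidistribution of Hecke translates (cf.~\cite{C-O-U}). We give a direct proof.

\begin{lemma}\label{lem:choice}
Suppose that $V$ is not split. Let $l_0\in L$ be primitive with $\Hc_{l_0}\subset\Hc$, and let $\alpha>\deg\Hc$. Then there is an anisotropic subspace $W\subset V$ of signature $(2,1)$, with $L_p\cap W_p$ unimodular, such that:
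\begin{enumerate}
\item[(i)] for some $l\in\Gamma_Ml_0$, the curve $\D_W$ meets $\Hc_l$ transversally at an ordinary CM point which lies on no other component of $\Hc$;
\item[(ii)] fewer than $\alpha\int_{X_W}\omega$ points of $X_W$ lie on $\Hc$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textit{Step 1: a first curve.} The vector $l_0$ lies in a unimodular sublattice $P\subset L_p$, of rank $1$ if $p\nmid(l_0,l_0)$ and of rank $2$ otherwise. By our assumption for $n=2$, the complement of $P$ has rank $\geq3$, so it contains a hyperbolic plane $U$. Choose $y\in P$ of unit norm with $(y,l_0)\ne0$, and let $W_p$ be spanned by $y$ and $U$. Then
\begin{equation}\label{eq:local}
L_p\cap W_p\text{ is unimodular, and }l_0^{\perp}\cap W_p\text{ is a hyperbolic plane.}
\end{equation}
These are open conditions on $W_p$ and $l_0$.

If $n=2$ and $\det V$ is a square, then $V$ is anisotropic, because it is not split. Otherwise there is a prime $v\nmid2p|A_L|$ such that $L_v$ contains the orthogonal sum of a hyperbolic plane and a unimodular anisotropic plane $P'$. Then $V_v$ contains the anisotropic ternary space $\langle v\rangle\oplus(P'\otimes\Q_v)$. In both cases, weak approximation in the Grassmannian gives an anisotropic $W\subset V$ of signature $(2,1)$ satisfying \eqref{eq:local}.

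Choose $a$ such that \eqref{eq:local} remains true for every vector congruent to $l_0$ modulo $p^aL_p$. Put $\Gamma=\{\gamma\in\Gamma_M\mid\gamma\equiv1\bmod p^a\}$. Let $\Lambda$ be the group of elements of $\SO(V)(\Q)\cap G$ which preserve $L_p$ and act trivially on $L_p/p^aL_p$. It contains and commensurates $\Gamma$, and it is dense in $G$ by weak approximation. We will replace $W$ by $\gamma W$ for a suitable $\gamma\in\Lambda$.

\textit{Step 2: a test function.} Let $G_W$ be the identity component of $\SO(W\otimes\R)$. Let $G^*$ be the set of $g\in G$ such that $g\D_W$ meets some $\Hc_l$, $l\in\Gamma l_0$, transversally at a point on no other component of $\Hc$. This set is open, nonempty, left $\Gamma$-invariant and right $G_W$-invariant. The image of $G_W$ in each simple factor of $G$ is noncompact, so $G_W$ acts ergodically on $\Gamma\backslash G$ by \cite{Mo}. Hence $G^*$ has full measure.

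Take a closed disc $B\subset\D_W$ of area $1$, and put $\Theta=N_B+\alpha\cdot1_{G\setminus G^*}$. By Lemma \ref{lem:mean}, $\Theta$ is upper semicontinuous and $\int\Theta=\deg\Hc$. For a compact symmetric neighbourhood $\mathcal{U}$ of $1\in G$, put $\Theta^+(g)=\sup_{u\in\mathcal{U}}\Theta(gu)$. This is bounded by the integrable function $N_{\mathcal{U}B}+\alpha$, and it decreases to $\Theta$ as $\mathcal{U}$ shrinks. We fix $\mathcal{U}$ with $\int\Theta^+<\alpha$.

\textit{Step 3: averaging.} Since $W$ is anisotropic, the $G_W$-orbit of the identity in $\Gamma\backslash G$ is compact. Convolve its invariant probability measure on the right with a continuous probability density supported in $\mathcal{U}$. The result has a bounded density $\phi$ on $\Gamma\backslash G$.

Consider the Hilbert space completion of the union of the spaces $L^2(\Gamma'\backslash G)$, where $\Gamma'$ runs over the finite-index subgroups of $\Gamma$ and all measures have mass $1$. The group $\Lambda$ acts on it unitarily by left translation. The vector of least norm in the closed convex hull of $\Lambda\phi$ is $\Lambda$-invariant. Being $\Gamma$-invariant, it lies in $L^2(\Gamma\backslash G)$. Since $\Lambda$ is dense, it is a constant, necessarily $1$.

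Thus convex combinations of translates of $\phi$ tend to $1$ in norm. They are uniformly bounded and $\Theta^+$ is integrable, so their pairings with $\Theta^+$ tend to $\int\Theta^+$. Hence $\langle\gamma_0\phi,\Theta^+\rangle<\alpha$ for some $\gamma_0\in\Lambda$.

This pairing is the integral against $\phi$ of the average of $\Theta^+(\gamma_0\delta g)$ over the finitely many cosets $\delta\in(\Gamma\cap\gamma_0^{-1}\Gamma\gamma_0)\backslash\Gamma$. We have $\Theta^+(gu)\geq\Theta(g)$ for $u\in\mathcal{U}$. Therefore, for some $\gamma=\gamma_0\delta\in\Lambda$, the function $h\mapsto\Theta(\gamma h)$, which lives on a compact quotient of $G_W$, has mean less than $\alpha$.

It follows that $\gamma\in G^*$. This gives a transversal intersection of $\D_{\gamma W}$ with some $\Hc_l$, $l\in\Gamma l_0$, at a point on no other component. It is the CM point given by the rational positive plane $l^{\perp}\cap\gamma W$. Since $\gamma^{-1}l\equiv l_0\bmod p^a$, this plane is hyperbolic over $\Q_p$, so the point is ordinary. This is (i) for $\gamma W$. Finally, the mean of $N_B(\gamma h)$ is at least the number of points of $X_{\gamma W}$ on $\Hc$ divided by the area of $X_{\gamma W}$. This gives (ii).
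\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:degree}]
Suppose first that $V$ is not split. Divide $\divi(F)$ by the greatest common divisor of its multiplicities, and call the resulting divisor $D_0$. Choose $l_0$ such that the multiplicity of $\Hc_{l_0}$ in $D_0$ is prime to $p$. For $\alpha>\deg\Hc$, take $W$ as in Lemma \ref{lem:choice}.

The curve $C=X_W$ is compact and of the type considered in \S\ref{ssec:curve}. By (i) it is not contained in $\Hc$. Let $D$ be the pullback of $D_0$ to $C$, and $S$ its support. A multiple of $D$ is the divisor of $F|_C$. The points of $S$ are CM points, since they are given by rational planes $l^{\perp}\cap W$. By Lemma \ref{lem:field}, $D$ is $\Gc$-invariant. By (i), its coefficient at an ordinary point is prime to $p$. Proposition \ref{prop:curve} (b) and (ii) give $\alpha>|S|/\chi\geq1/(7p^2)$. Now let $\alpha$ tend to $\deg\Hc$.

Suppose next that $V$ is split. Then $\D_L$ is a product of two upper half planes, and each $\Hc_l$ is the graph of a M\"obius transformation. We regard $F$ as a rational section of a line bundle on $C\times C$, where $C$ is a compactified principal modular curve of level $\geq3$. Put $\chi=2g(C)-2+\#\{\text{cusps}\}$.

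For general $z$, the divisor $\Hc$ meets $C\times\{z\}$ in $d\geq1$ distinct points $y_i(z)$, at which $F$ has orders $c_i\ne0$. The maps $y_i$ are local isomorphisms. The class of $\sum c_i\,y_i(z)$ is locally constant, because the restricted line bundle and the orders at the cusps are. Differentiating the Abel--Jacobi map gives $\sum c_i\,y_i^*\eta=0$ for every holomorphic differential $\eta$ on $C$. By Riemann--Roch, $h^0(\sum y_i(z))\geq2$, so $C$ has gonality at most $d$.

By Abramovich \cite{Ab}, the gonality is at least $7/800$ times the index of the modular group in ${\rm PSL}_2(\Z)$, and this index is $6\chi$. We have $\int_{C\times C}\omega^2=\chi^2/2$, and the image of $\Hc$ has area $d\chi$. So $\deg\Hc=2d/\chi\geq21/200>1/(7p^2)$.
\end{proof}

\section{Finiteness in all dimensions}\label{sec:finite}

In \S\ref{ssec:siegel} we bound the degree from above, uniformly in $n$. For reflective divisors, estimates of this kind appear in \cite{Ma2} and \cite{L-W}. In \S\ref{ssec:end} we compare the two bounds.

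\subsection{Siegel's formula}\label{ssec:siegel}

Let $e$ be the exponent of $A_L$, and put $\kappa=1+n/2$ and $Q(x)=-(x,x)/2$. Let $\Hc(t,d)$ be the union of the $\Hc_l$ over the primitive $l\in L$ with $Q(l)=t$ and $\divi(l)=d$. It is empty unless $d$ divides both $e$ and $2t$. Siegel's formula \cite{Si} reads
\begin{equation}\label{eq:siegel}
\deg\Hc(t,d)=c_n\,\frac{t^{\kappa-1}}{\sqrt{|A_L|}}\prod_v\delta_v(t,d),\qquad c_n=\frac{(2\pi)^{\kappa}}{2\,(n/2)!}.
\end{equation}
The product runs over the primes in increasing order, and
\[
\delta_v(t,d)=\lim_{a\to\infty}v^a\,{\rm vol}\{x\in L_v\setminus vL_v\mid(x,L_v)=d\Z_v,\ Q(x)\equiv t\bmod v^a\}
\]
with ${\rm vol}(L_v)=1$. The formula expresses that $\SO(V)$ and $\SO(l^{\perp})$ both have Tamagawa number $2$ \cite{We}, and it holds for all $n\geq1$. See \cite{Ku} for its relation with Eisenstein series.

Usually \eqref{eq:siegel} is stated as an average over the components of the Shimura variety. But $\Hc(t,d)$ is defined by local conditions, so it is the part on $X_V$ of a divisor rational over $\Q$ \cite[\S1]{Ku}. The components are conjugate, so they all give the same degree.

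By Stirling's formula and $4\pi\exp(1)<35$, we have
\begin{equation}\label{eq:cn}
c_n\ll(35/(n+2))^{\kappa}.
\end{equation}

Let $d\mid e$. For $v\nmid2e$, the density is $v^{-n-1}$ times the number of nonzero solutions of $Q(x)=t$ over $\F_v$. If $n\geq3$, it is at most $1+v^{-2}$. If $n=2$, it is at most $1+v^{-2}$ for $v\nmid t$ and at most $1+v^{-1}$ for $v\mid t$. If $n=1$, it is at most $1$ for $v\mid t$, and otherwise it equals $1+\psi(v)/v$ for an odd quadratic character $\psi$ modulo $8te$. Since $L(1,\psi)\ll\log(8te)$, we obtain
\begin{equation}\label{eq:good}
\prod_{v\nmid2e}\delta_v(t,d)\ll1\quad(n\geq3),\qquad\prod_{v\nmid2e}\delta_v(t,d)\ll_\varepsilon(te)^{\varepsilon}\quad(n\leq2).
\end{equation}

For $v\mid2e$, take a Jordan decomposition $L_v=\bigoplus_{h=0}^{a_v}L_h(v^h)$, where $L_h$ is unimodular of rank $n_h$ and $a_v=\ord_v(e)$. Let $\delta_v^+(t,j)$ be the density defined by the same limit, but taken over all $x\in L_v$ with $(x,L_v)\subset v^j\Z_v$. We write $r^+=\max(r,0)$.

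\begin{lemma}\label{lem:density}
We have
\[
\delta_v^+(t,j)\leq8\sum_{h,b}v^{h+2b-bn_h}\prod_{i\ne h}v^{-n_i(j-i)^+},
\]
where the sum is over the pairs with $n_h>0$, $b\geq(j-h)^+$ and $h+2b\leq\ord_v(2t)$.
\end{lemma}

\begin{proof}
On the primitive vectors of a unimodular $\Z_v$-lattice, the map $y\mapsto(y,y)$ sends Haar measure to a measure of density at most $8$. Indeed, by Hensel's lemma this density is constant on residue classes modulo $v$, or modulo $8$ if $v=2$. This settles $v=2$. For odd $v$, a quadric contains at most the fraction $2/v$ of the points of an affine space over $\F_v$.

Write $x=\sum x_i$. The condition $(x,L_v)\subset v^j\Z_v$ means that $x_i\in v^{(j-i)^+}L_i$ for all $i$. If $Q(x)$ is close to $t$, then some component has the form $x_h=v^by$ with $y\in L_h$ primitive and $h+2b\leq\ord_v(2t)$. Fix such a pair $(h,b)$ and fix the other components. Then $(x,x)$ is $v^{h+2b}(y,y)$ plus a constant, so integration over $x_h$ contributes at most $8v^{h+2b-bn_h}$. The remaining factor is the volume of the range of the other components.
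\end{proof}

Let $\Hc'_{\leq m}$ be the union of the $\Hc_l$ over the primitive vectors $l$ of index $\leq2m$.

\begin{proposition}\label{prop:upper}
For $n\geq3$ we have
\begin{align}
\deg\Hc_{\leq m}&\ll_\varepsilon c_n\,m^{\kappa}\,|A_L|^{-1/2+\varepsilon},\label{eq:up1}\\
\deg\Hc'_{\leq m}&\ll_\varepsilon c_n\,m^{\kappa+1}\,e^{-1/2+\varepsilon}\qquad\text{if $L$ is primitive.}\label{eq:up2}
\end{align}
For $n\leq2$ the same estimates hold with an additional factor $m^{\varepsilon}$.
\end{proposition}

\begin{proof}
We will use the divisor bound $\prod_{v\mid2e}16(a_v+1)\ll_\varepsilon e^{\varepsilon}$.

Sum \eqref{eq:siegel} over $d$ and over $t\leq m$. For given $t$, the primes $v\mid2e$ contribute at most $\prod_v\delta_v^+(t,0)$. By Lemma \ref{lem:density}, $\delta_v^+(t,0)\leq8\sum v^{h+b}$, summed over the pairs with $h\leq a_v$ and $v^{h+2b}\mid2t$. Expand the product. A given choice of pairs $(h_v,b_v)$ occurs for at most $2m/\prod v^{h_v+2b_v}$ values of $t$. Hence
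\[
\sum_{t\leq m}\prod_{v\mid2e}\delta_v^+(t,0)\leq2m\prod_{v\mid2e}\Bigl(8\sum_{h\leq a_v}\sum_{b\geq0}v^{-b}\Bigr)\ll_\varepsilon m\,e^{\varepsilon}.
\]
Together with \eqref{eq:good} this gives \eqref{eq:up1}.

The divisor $\Hc'_{\leq m}$ is the union of the $\Hc(t,d)$ with $d\mid e$, $2t=du$ and $1\leq u\leq2m$. Fix one of them, and put $j=\ord_v(d)$. Lemma \ref{lem:density} gives
\[
\delta_v(t,d)\leq16(a_v+1)\,v^{\ord_v(2t)}\prod_iv^{-n_i(j-i)^+}.
\]
Now use $t\leq md$, together with $\kappa=\sum n_i/2$ and $\ord_v|A_L|=\sum i\,n_i$. Since $(j-i)/2-(j-i)^+=-|j-i|/2$, we obtain
\[
\frac{t^{\kappa-1}}{\sqrt{|A_L|}}\prod_{v\mid2e}\delta_v(t,d)\leq2m^{\kappa}\prod_{v\mid2e}16(a_v+1)\,v^{-\sum_in_i|j-i|/2}.
\]
As $L$ is primitive, $n_0>0$ for odd $v$, and $n_0+n_1>0$ for $v=2$. Also $n_{a_v}>0$. So $\sum_in_i|j-i|$ is at least $a_v$ for odd $v$, and at least $a_2-1$ for $v=2$. The right side is therefore $\ll_\varepsilon m^{\kappa}e^{-1/2+\varepsilon}$. Summing over $d$ and $u$ and using \eqref{eq:good} gives \eqref{eq:up2}.
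\end{proof}

\subsection{Completion of the proof}\label{ssec:end}

Let $\Hc$ be $\Hc_{\leq m}$ or $\Hc'_{\leq m}$. Suppose that a meromorphic modular form for $\Ost(L)$ has nonzero divisor supported on $\Hc$. We claim that
\begin{equation}\label{eq:lower}
\deg\Hc\gg_\varepsilon e^{-\varepsilon}\quad(n\ne2),\qquad\deg\Hc\gg_\varepsilon m^{-2}e^{-\varepsilon}\quad(n=2).
\end{equation}
We take $M=4|A_L|$. If $n\ne2$, let $p$ be the least odd prime not dividing $e$. By Chebyshev's estimate, $p\ll\log(3e)$. For $n\geq3$ the claim now follows from Theorem \ref{thm:degree}.

For $n=2$, let $p$ be the least prime $>2m$ not dividing $e$, so that $p\ll m\log(3e)$. The norms of the primitive vectors defining $\Hc$ have the form $-du$ with $d\mid e$ and $u\leq2m$. They are prime to $p$, and Theorem \ref{thm:degree} applies again.

For $n=1$, let $S$ be the image of $\Hc$ in the curve $X_V$. Since $\Hc$ is a union of divisors $\Hc(t,d)$, the set $S$ is a $\Gc$-stable set of CM points, and $\deg\Hc=|S|/\chi$. The group $\SO(L)\cap G$ contains $\Gamma_M$ with index at most $M^9$. It also contains the image of the norm one units of the even Clifford algebra of $L$, which is a quaternion order of reduced discriminant $|A_L|/2$. By the area formula for such unit groups \cite[Chapter 39]{Vo}, we get $\log\chi\ll\log(3|A_L|)\ll\log(3e)$. The claim follows from Proposition \ref{prop:curve} (a).

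\begin{proof}[Proof of Theorem \ref{main}]
Part (3) is Proposition \ref{prop:high}. For (2), compare \eqref{eq:lower} with \eqref{eq:up1} and \eqref{eq:cn}. When $n\geq3$ we obtain
\[
|A_L|^{1/2-2\varepsilon}\ll_\varepsilon(35m/(n+2))^{\kappa},
\]
and it remains to square and rename $\varepsilon$. When $n=1$ there is an extra factor $m^{\varepsilon}$. It can be absorbed in $|A_L|^{\varepsilon}$, because the assertion is trivial for $m\geq|A_L|$. When $n=2$ we obtain $|A_L|^{1/2-2\varepsilon}\ll_\varepsilon m^{4+\varepsilon}$. This proves (2).

For fixed $m$, the right side of the first inequality in (2) tends to $0$ as $n\to\infty$. So both $n$ and $|A_L|$ are bounded. Lattices of bounded rank and discriminant form finitely many isometry classes, and (1) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:index}]
Compare \eqref{eq:lower} with \eqref{eq:up2} and \eqref{eq:cn}, taking $\varepsilon=1/8$. For all $n\geq1$ we obtain
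\[
e^{1/4}\ll m^4\,(35m/(n+2))^{\kappa}.
\]
For fixed $m$ this bounds $n$ and $e$, and hence also $|A_L|\leq e^{n+2}$.
\end{proof}

\end{document}
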